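\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\two}{\mathbf{2}}
\newcommand{\Qv}{\mathsf{Q}}
\newcommand{\Uh}{\mathsf{U}}
\newcommand{\Aut}{\mathcal{A}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\src}{\mathrm{src}}
\newcommand{\tgt}{\mathrm{tgt}}
\newcommand{\lab}{\mathrm{lab}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\sw}{\mathrm{sw}}
\renewcommand{\theenumi}{\roman{enumi}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[The finite basis problem for quasi-identities]{Partial functions and the undecidability of the finite basis problem for quasi-identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether the quasi-identities of a finite algebra have a finite basis, even when the algebra has a single binary operation. This settles the quasi-equational form of Tarski's finite basis problem. More precisely, we show that the problem is $\Sigma^0_2$-hard.

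For skew lattices, the result marks a limit of representation theory. Leech found finitely many axioms for the algebras of partial functions under restriction and override. Using non-commutative Priestley duality, we show that once the functions take values in a finite algebra, whose operations are applied pointwise, it is undecidable whether such a finite axiomatization exists.
\end{abstract}
\maketitle

\section{Introduction}
The partial functions from a set $X$ to a set $Y$ form a \emph{skew lattice}, a kind of non-commutative lattice, under the operations of restriction and override. Leech \cite{Leech} characterized the algebras which embed into such skew lattices by finitely many identities. Bauer, Cvetko-Vah, Gehrke, van Gool and Kudryavtseva \cite{BCGGK} explained this theorem by a duality: every model of the identities is an algebra of local sections of a sheaf over a local Priestley space. See \cite{BG} for a further development of their duality.

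The sheaves which motivate \cite{BCGGK} are sheaves of rings and of MV-algebras, so their sections can also be combined pointwise. Suppose, then, that the set of values is an algebra $M$, and add its operations to restriction and override. Can the resulting algebras of partial functions still be described by finitely many axioms? Axiomatizing partial functions with additional operations is a recurring aim of the subject \cite{BJSV,JS,BKM}. We consider the case which looks most favourable, where $M$ is finite.

By passing to stalks, the duality turns this question into a classical problem of universal algebra. A finite algebra is \emph{finitely q-based} if all of its quasi-identities follow from finitely many of them. We will see that the algebras of $M$-valued partial functions are finitely axiomatizable exactly when $M$ is finitely q-based. A finite group is finitely q-based if and only if its Sylow subgroups are abelian \cite{Ol}, and some finite lattices are not finitely q-based \cite{Belkin}. General sufficient conditions were found by Pigozzi \cite{Pigozzi} and by Mar\'oti and McKenzie \cite{MM}. For identities, Tarski asked whether the existence of a finite basis can be decided from the operation tables, and McKenzie \cite{McK96} proved that it cannot. The corresponding problem for quasi-identities (see \cite{MM,JMM,Jackson}) has, as far as we know, remained open.

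We prove that \emph{it is undecidable whether a finite algebra with one binary operation is finitely q-based}. It follows that \emph{it is undecidable whether the algebras of partial functions with values in a given finite algebra are finitely axiomatizable}. The proof does not use McKenzie's construction. On the contrary, by a translation due to Jackson \cite{Jackson}, our theorem implies a strengthening of McKenzie's (see Section~\ref{s:conc}).

The idea is the following. The algebras we consider contain a directed graph, and their quasi-identities say that certain nodes cannot be reached from a fixed origin. In general this takes one axiom for each length of path. Three axioms suffice, however, if some equation is available to mark the reachable nodes. We provide such an equation, but it has a parameter, and the parameter must be a two-colouring of a second graph, which is the Stone dual of a pair of Boolean algebras. A forbidden path of length $m$ in the first graph maps the second graph into a finite graph $\Gamma_m$ produced by an automaton. As a result, the axiom for length $m$ is redundant exactly when $\Gamma_m$ is bipartite, and this condition can encode a computation.

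This conditional marking is the new ingredient. The contrast between bounded and unbounded recursion behind it is familiar from database theory \cite{GMSV}. Describing configuration graphs by automata is standard, and colouring problems for graphs so described are known to be undecidable; see \cite{CM}. Our passage to a single operation is in the spirit of McKenzie's type reduction for identities \cite{McK84}.

Section~\ref{s:prel} contains the background and the statement of the main theorem (Theorem~\ref{th:main}). We then construct the graphs $\Gamma_m$ (Section~\ref{s:graphs}) and a finite many-sorted algebra (Section~\ref{s:algebra}), whose quasi-identities we determine completely (Section~\ref{s:reconstruct}). The result is transferred to one binary operation (Section~\ref{s:groupoid}) and to skew lattices (Section~\ref{s:skew}). The proof is assembled in Section~\ref{s:proof}, and Section~\ref{s:conc} discusses consequences and remaining questions.

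\section{Algebras of functions and of partial functions}\label{s:prel}
Our reference for universal algebra is \cite{BS}. All signatures are finite. A many-sorted algebra has finitely many sorts, each of them non-empty. A \emph{groupoid} is a set with one binary operation. We write $\two=\{0,1\}$.

\subsection{Quasi-identities}
A \emph{Horn clause} is a universally quantified implication
\begin{equation}\label{eq:horn}
s_1=t_1\ \&\ \cdots\ \&\ s_k=t_k\ \Longrightarrow\ \psi \qquad (k\geq 0),
\end{equation}
where $\psi$ is an equation $s_0=t_0$ or the false statement $\bot$. In the first case the clause is a \emph{quasi-identity}. A class is \emph{finitely axiomatizable} if it is the class of models of one first-order sentence.

For an algebra $M$, let $\Qv(M)$ be the class of algebras which embed into a power $M^X$, and let $\Uh(M)$ be defined in the same way with $X\neq\emptyset$. Thus $A\in\Uh(M)$ if and only if homomorphisms $A\to M$ exist and separate the elements of each sort. If $M$ is finite, then $\Qv(M)$ and $\Uh(M)$ are the classes of models of the quasi-identities and of the Horn clauses of $M$, respectively \cite[\S V.2]{BS}.

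\begin{lemma}\label{lem:basic}
Let $M$ and $M'$ be finite one-sorted algebras.
\begin{enumerate}
\item $M$ is finitely q-based if and only if $\Qv(M)$ is finitely axiomatizable, if and only if $\Uh(M)$ is finitely axiomatizable.
\item If $M$ and $M'$ have the same universe and the same term operations, and $M$ is finitely q-based, then so is $M'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The first equivalence holds by compactness. The second holds because the two classes differ at most by the one-element algebras.

(ii) Fix terms translating each signature into the other. An algebra $A'$ lies in $\Uh(M')$ if and only if its translation lies in $\Uh(M)$ and translating back returns $A'$. The last condition is a finite set of identities.
\end{proof}

\subsection{Skew lattices}
A \emph{skew lattice with zero} is an algebra $(S,\wedge,\vee,0)$ with two associative idempotent operations, satisfying $x\wedge 0=0=0\wedge x$ and
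\[ x\wedge(x\vee y)=x\vee(x\wedge y)=(y\vee x)\wedge x=(y\wedge x)\vee x=x. \]
It is \emph{left-handed} if $x\wedge y\wedge x=x\wedge y$, and \emph{strongly distributive} if $\wedge$ distributes over $\vee$ from both sides.

For a non-empty set $A$, let $P_A$ be $A$ with a new element $0$, and put
\[ x\wedge y=\begin{cases}x&\text{if }y\neq0,\\ 0&\text{if }y=0,\end{cases}
\qquad
x\vee y=\begin{cases}y&\text{if }y\neq0,\\ x&\text{if }y=0.\end{cases} \]
This is a left-handed strongly distributive skew lattice with zero. If $A$ is an algebra whose operations have positive arity, we extend them to $P_A$ by giving them the value $0$ whenever some argument is $0$, and we count them among the operations of $P_A$.

Reading $0$ as `undefined', the power $(P_A)^X$ is the algebra of all partial functions from $X$ to $A$, with restriction $\wedge$, override $\vee$, the empty function, and the pointwise operations. So $\Qv(P_A)$ is, up to isomorphism, the class of \emph{algebras of $A$-valued partial functions}.

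\subsection{Stalks}
We will use the following part of non-commutative Priestley duality.

\begin{theorem}[\cite{BCGGK}, Propositions 6.1 and 7.6]\label{th:stalks}
Let $S$ be a left-handed strongly distributive skew lattice with zero. For a homomorphism $h$ from $S$ onto the lattice $\two$, define
\[ a\sim_h b\iff \exists c,d\in S:\ h(c)=0,\ h(d)=1,\ (a\wedge d)\vee c=(b\wedge d)\vee c. \]
\begin{enumerate}
\item The relation $\sim_h$ is a congruence, $h^{-1}(0)$ is one of its classes, and the quotient is $P_{S_h}$, where $S_h$ is the set of the other classes.
\item If $a\sim_h b$ for every $h$, then $a=b$.
\end{enumerate}
\end{theorem}
The sets $S_h$ are the stalks of the sheaf dual to $S$.

\subsection{Statement of the main theorem}
Let $W_0,W_1,\dots$ be the standard list of the computably enumerable sets. The set of indices $e$ for which $W_e$ is finite is $\Sigma^0_2$-complete \cite[\S IV.3]{Soare}.

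\begin{theorem}\label{th:main}
From an index $e$ one can compute a finite groupoid $G$ for which the following are equivalent:
\begin{enumerate}
\item $W_e$ is finite;
\item $G$ is finitely q-based;
\item the class $\Qv(P_G)$ of algebras of $G$-valued partial functions is finitely axiomatizable.
\end{enumerate}
Hence properties \textup{(ii)} and \textup{(iii)} of a finite groupoid are $\Sigma^0_2$-hard, and in particular undecidable.
\end{theorem}

\section{From a machine to a sequence of graphs}\label{s:graphs}
An \emph{automaton} $\Aut$ consists of a finite set $Q$ of states, an initial state $q_0$, a non-empty set $F\subseteq Q$ of accepting states, and a function $\tau:Q\times\two\times\two\to Q$. The \emph{run} of $\Aut$ on a pair of words $v,w\in\two^m$ is the sequence $q_0,q_1,\dots,q_m$ with $q_i=\tau(q_{i-1},v_i,w_i)$.

Let $\Gamma_m$ be the directed graph with vertex set $\two^m$ whose edges are the pairs $(v,w)$ on which the run ends in $F$. A directed graph is \emph{bipartite} if its vertices can be coloured by $0$ and $1$ so that the two ends of every edge have different colours.

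\begin{proposition}\label{prop:graphs}
From an index $e$ one can compute an automaton such that $W_e$ is finite if and only if $\Gamma_m$ is bipartite for all but finitely many $m$.
\end{proposition}
\begin{proof}
A \emph{counter machine} has finitely many states and finitely many counters, which hold natural numbers. In one step it changes its state and changes each counter by at most one, in a way determined by the state and by which counters are zero. Counter machines simulate Turing machines \cite{Minsky}. So from $e$ we can compute a counter machine which starts in a state $\mathsf{start}$ with empty counters, runs forever, and enters another state $\mathsf{signal}$ once for each element of $W_e$. By inserting an idle step after every step, we arrange that $\mathsf{signal}$ is entered only at even times. Let $r$ be the number of counters.

For $n\geq0$, we define a directed graph $\Delta_n$. Its vertices are the triples $(s,\bar c,k)$, where $s$ is a state, $\bar c\in\{0,\dots,n\}^r$ and $0\leq k\leq n$. It has two kinds of edges between these vertices:
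\begin{itemize}
\item $(s,\bar c,k)\to(s',\bar c',k+1)$, if one step leads from $(s,\bar c)$ to $(s',\bar c')$;
\item $(\mathsf{signal},\bar c,n)\to(\mathsf{start},\bar 0,0)$, for every $\bar c$.
\end{itemize}
At most one edge leaves each vertex, so every cycle of the underlying multigraph is a directed cycle. A directed cycle must use an edge of the second kind. It therefore passes through $(\mathsf{start},\bar0,0)$ and follows the first $n$ steps of the actual computation, during which no counter exceeds $n$. Thus $\Delta_n$ has a cycle if and only if the machine is in state $\mathsf{signal}$ at time $n$. In that case the cycle is unique and has odd length $n+1$. Hence $W_e$ is finite if and only if almost all $\Delta_n$ are bipartite.

Write the vertex $(s,\bar c,k)$ as a word with positions $0,\dots,n$. Every letter records $s$, and the word has $r+1$ further tracks, carrying one mark each, at the positions $c_1,\dots,c_r,k$. Replace the letters by binary blocks of a fixed length $l$.

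Reading two binary words in parallel, a finite automaton can check that both have this form. It can also record the two states, which marks are at the first or last position, and whether each mark of the second word is at the same position as in the first, one position to the left, or one position to the right. These data determine whether the pair is an edge. We obtain an automaton for which $\Gamma_{l(n+1)}$ is $\Delta_n$ together with isolated vertices, while all other $\Gamma_m$ have no edges.
\end{proof}

\section{From a sequence of graphs to a finite algebra}\label{s:algebra}
In this section and the next, we fix an automaton $\Aut=(Q,q_0,F,\tau)$. We first write down a list of Horn clauses and then construct a finite algebra which satisfies them.

\subsection{The signature}
There are six sorts. The sorts $B$ and $C$ carry the operations of Boolean algebras, including $0$ and $1$. The elements of the sorts $N$, $E$, $T$ and $R$ are called \emph{nodes}, \emph{links}, \emph{tokens} and \emph{records}. There is a constant node $o$, the \emph{origin}, and the remaining operations are
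\begin{gather*}
\partial_0,\partial_1:B\to C,\qquad \kappa_q:N\to C\quad(q\in Q),\qquad \pos:T\to N,\\
\src,\tgt:E\to N,\qquad \lab:E\to B,\qquad \rho:N\to R,\qquad \gamma:N\times B\to R.
\end{gather*}
We write $\delta b$ for the symmetric difference of $\partial_0b$ and $\partial_1b$. For $c\in C$ we put $c^1=c$ and $c^0=\neg c$.

One should think of $B$ and $C$ as the algebras of sets of vertices and of sets of edges of a graph, with $\partial_0b$ and $\partial_1b$ consisting of the edges which start and end in $b$. Then $\delta b=1$ says that $b$ is a two-colouring. The nodes and links form a separate graph.

\subsection{The axioms}
Consider the following conditions, for all nodes $n,n'$, links $e$, tokens $x,y$ and elements $b,b'\in B$.
\begin{enumerate}
\item[(A1)] $B$ and $C$ are Boolean algebras, $\partial_0$ and $\partial_1$ are homomorphisms, and $0\neq1$ in $C$.
\item[(A2)] The elements $\kappa_q(n)$, $q\in Q$, are pairwise disjoint and have join $1$. Moreover, $\kappa_{q_0}(o)=1$ and $\bigvee_{q\in F}\kappa_q(\pos\,x)=1$.
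\item[(A3)] A link $e$ is determined by the triple $(\src\,e,\lab\,e,\tgt\,e)$, and for all $q\in Q$ and $i,j\in\two$,
\[ \kappa_q(\src\,e)\wedge(\partial_0\lab\,e)^i\wedge(\partial_1\lab\,e)^j\leq\kappa_{\tau(q,i,j)}(\tgt\,e). \]
\item[(A4)] The map $\rho$ is injective, and
\begin{align*}
\gamma(n,b)=\gamma(n',b')&\iff n=n'\ \&\ \delta b=\delta b',\\
\rho(n)=\gamma(n',b)&\implies n=n'\ \&\ \delta b=1.
\end{align*}
\item[(A5)] The following three implications hold:
\begin{align*}
\delta b=1&\implies\rho(o)=\gamma(o,b),\\
\rho(\src\,e)=\gamma(\src\,e,b)&\implies\rho(\tgt\,e)=\gamma(\tgt\,e,b),\\
\rho(n)=\gamma(n,b)\ \&\ \pos\,x=\pos\,y=n&\implies x=y.
\end{align*}
\end{enumerate}
Together these are finitely many Horn clauses. We call their models \emph{admissible}.

A node is \emph{crowded} if it is the position of two distinct tokens. A \emph{path of length $m$} from $n_0$ to $n_m$ consists of nodes $n_0,\dots,n_m$ and links $e_1,\dots,e_m$ with $\src\,e_i=n_{i-1}$ and $\tgt\,e_i=n_i$. For each $m\geq0$ we have one more axiom, which is a quasi-identity with conclusion $x=y$:
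\begin{enumerate}
\item[$(\pi_m)$] There is no path of length $m$ from $o$ to a crowded node.
\end{enumerate}

We say that an admissible algebra is \emph{colourable} if $\delta b=1$ for some $b\in B$, and that a node $n$ is \emph{marked} if $\rho(n)=\gamma(n,b)$ for some $b\in B$.

\begin{lemma}\label{lem:marked}
Let $A$ be admissible.
\begin{enumerate}
\item If $A$ is not colourable, then no node is marked.
\item If $A$ is colourable, then the set of marked nodes contains $o$, contains the target of every link whose source it contains, and contains no crowded node. In particular, $A$ satisfies every $(\pi_m)$.
\item If $\delta b=1$, then $n$ is marked if and only if $\rho(n)=\gamma(n,b)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (ii) restates (A5). If $\rho(n)=\gamma(n,b')$, then $\delta b'=1$ by (A4), which gives (i). If also $\delta b=1$, then $\gamma(n,b')=\gamma(n,b)$ by (A4), which gives (iii).
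\end{proof}

\subsection{The finite algebra}
We define three algebras by the following table, in which $\mathbf 1$ is the one-element Boolean algebra.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
 & M_1 & M_2 & M_3\\ \hline
B & \two\times\two & \two & \mathbf1\\
C & \two & \mathbf1 & \mathbf1\\
N & Q & \two & \two\\
o & q_0 & 1 & 1\\
E & \{(n,b,n'):n'=\tau(n,b)\} & N\times B\times N & \{(n,b,n'):n\leq n'\}\\
T & F & \two & \{0,0',1\}\\
R & N\times\two & N\times\two & N\times\two\\
\rho(n) & (n,1) & (n,1) & (n,n)\\
\gamma(n,b) & (n,\delta b) & (n,1) & (n,1)
\end{array}
\]
In each algebra, $\src$, $\lab$ and $\tgt$ are the three projections. The map $\pos$ is the inclusion, except that $\pos\,0'=0$ in $M_3$. In $M_1$, the maps $\partial_0$ and $\partial_1$ are the two projections, and $\kappa_q(n)=1$ if and only if $n=q$. In $M_2$ and $M_3$ there is only one choice for the maps into $C$. We put
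\[ M_\Aut:=M_1\times M_2\times M_3. \]

The algebras are chosen so that the equation $\rho(n)=\gamma(n,b)$
\begin{equation}\label{eq:meaning}
\text{means $\delta b=1$ in $M_1$,\quad always holds in $M_2$,\quad means $n=1$ in $M_3$.}
\end{equation}

\begin{lemma}\label{lem:sound}
Every member of $\Uh(M_\Aut)$ is admissible and satisfies every $(\pi_m)$.
\end{lemma}
\begin{proof}
Such an algebra has a homomorphism to $M_1$, so $0\neq1$ in its sort $C$. All other axioms are quasi-identities, and it suffices to check them in each $M_i$. Those in (A1)--(A4) can be read off the table; note that every equation of sort $C$ is true in $M_2$ and $M_3$.

The first two implications of (A5) follow from \eqref{eq:meaning}. For $M_3$ we use here that $o=1$ and that a link with source $1$ has target $1$. The third implication and the axioms $(\pi_m)$ hold in $M_1$ and $M_2$ because $\pos$ is injective there. In $M_3$, the premises of each of them force both tokens to have position $1$, and there is only one such token.
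\end{proof}

\section{Reconstructing an algebra from its homomorphisms}\label{s:reconstruct}
We now show that our axioms define $\Uh(M_\Aut)$, and then determine which of the axioms $(\pi_m)$ are needed.

\subsection{Three families of homomorphisms}
Let $A$ be admissible, with sorts $B,C,N,E,T,R$. A record is \emph{spare} if it is not a value of $\rho$ or $\gamma$. A set of nodes is \emph{closed} if it contains $o$, all marked nodes, and the target of every link whose source it contains.

\begin{lemma}\label{lem:homs}
Let $A$ be admissible.
\begin{enumerate}
\item Every Boolean homomorphism $p:C\to\two$ extends to a homomorphism $A\to M_1$.
\item Any Boolean homomorphism $B\to\two$, any map $N\to\two$ sending $o$ to $1$, and any map from the spare records to $\two\times\two$ extend jointly to a homomorphism $A\to M_2$.
\item Let $D\subseteq N$ be closed. The characteristic function of $D$ and any map $\{x\in T:\pos\,x\notin D\}\to\{0,0'\}$ extend jointly to a homomorphism $A\to M_3$.
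\end{enumerate}
\end{lemma}
\begin{proof}
We first define a map $h$ on all sorts except $R$. In each case a link $e$ will be sent to $(h(\src\,e),h(\lab\,e),h(\tgt\,e))$.

In case (i), let $h(b)=(p(\partial_0b),p(\partial_1b))$, let $h(n)$ be the unique $q$ with $p(\kappa_q(n))=1$, and send a token $x$ to $h(\pos\,x)$. By (A2), $h(o)=q_0$ and tokens are sent into $F$. By (A3), links are sent to links. In case (ii), send a token $x$ to $h(\pos\,x)$; every triple is a link of $M_2$. In case (iii), send the tokens with position in $D$ to $1$; since $D$ is closed, $h(o)=1$ and links are sent to links. In all three cases $h$ preserves the operations not involving $R$.

On records we put
\[ h(\rho(n))=\rho(h(n)),\qquad h(\gamma(n,b))=\gamma(h(n),h(b)). \]
By (A4), only two kinds of coincidence have to be checked. If $\gamma(n,b)=\gamma(n,b')$, then $\delta b=\delta b'$, so $\delta h(b)=\delta h(b')$ and the two prescribed values agree. If $\rho(n)=\gamma(n,b)$, then $\delta b=1$ and $n$ is marked. Hence $\delta h(b)=1$, and in case (iii) also $h(n)=1$, so the two values agree by \eqref{eq:meaning}. Finally, no operation takes a record as an argument, so the values on spare records can be chosen freely.
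\end{proof}

\begin{proposition}\label{prop:complete}
An algebra belongs to $\Uh(M_\Aut)$ if and only if it is admissible and satisfies every $(\pi_m)$.
\end{proposition}
\begin{proof}
One direction is Lemma~\ref{lem:sound}. Let $A$ be admissible and satisfy every $(\pi_m)$. Both $B$ and $C$ are non-trivial by (A1), and $N$ is closed, so Lemma~\ref{lem:homs} gives a homomorphism from $A$ to each $M_i$. It therefore suffices to separate any two distinct elements of the same sort by a homomorphism to some $M_i$.

Let $D$ be the least closed set of nodes. We claim that $D$ contains no crowded node. If $A$ is colourable, then $D$ is the set of marked nodes and the claim holds by Lemma~\ref{lem:marked}(ii). Otherwise no node is marked, $D$ is the set of nodes reachable from $o$, and the claim holds by the axioms $(\pi_m)$.

Elements of $C$ are separated by Lemma~\ref{lem:homs}(i). Elements of $B$ and nodes are separated by Lemma~\ref{lem:homs}(ii). Hence so are links, by (A3), and tokens with different positions. If two distinct tokens have the same position, then this position is crowded and lies outside $D$. Lemma~\ref{lem:homs}(iii) lets us send one of them to $0$ and the other to $0'$.

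It remains to consider records. By Lemma~\ref{lem:homs}(ii), we can separate a spare record from any other record. We can also separate two records of the form $\rho(n)$ or $\gamma(n,b)$ which come from different nodes, since in $M_2$ the node is the first coordinate of the record. Three cases are left.
\begin{itemize}
\item The records are $\gamma(n,b)\neq\gamma(n,b')$. Then $\delta b\neq\delta b'$ by (A4), and we apply Lemma~\ref{lem:homs}(i) with $p(\delta b)\neq p(\delta b')$.
\item The records are $\rho(n)\neq\gamma(n,b)$, and $\delta b\neq1$. We apply Lemma~\ref{lem:homs}(i) with $p(\delta b)=0$.
\item The records are $\rho(n)\neq\gamma(n,b)$, and $\delta b=1$. Then $A$ is colourable, so $D$ is the set of marked nodes, and $n\notin D$ by Lemma~\ref{lem:marked}(iii). A homomorphism from Lemma~\ref{lem:homs}(iii) sends the two records to $(0,0)$ and $(0,1)$.\qedhere
\end{itemize}
\end{proof}

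\subsection{The redundant axioms}
The graphs $\Gamma_m$ enter through the following proposition.

\begin{proposition}\label{prop:redundant}
Let $m\geq1$.
\begin{enumerate}
\item If $\Gamma_m$ is bipartite, then every admissible algebra satisfies $(\pi_m)$.
\item If $\Gamma_m$ is not bipartite, then some finite admissible algebra fails $(\pi_m)$ and satisfies $(\pi_k)$ for all $k\neq m$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Suppose that an admissible algebra $A$ has a path of length $m$ from $o$ to a crowded node, and let $b_1,\dots,b_m$ be the labels of its links. Let $\chi:\two^m\to\two$ be a two-colouring of $\Gamma_m$. Write $\chi$ as a Boolean term and put $b=\chi(b_1,\dots,b_m)\in B$.

Let $p:C\to\two$ be any Boolean homomorphism, and define $v,w\in\two^m$ by $v_i=p(\partial_0b_i)$ and $w_i=p(\partial_1b_i)$. An extension of $p$ to a homomorphism $A\to M_1$ sends the nodes of the path to the run of $\Aut$ on $(v,w)$. The last node is the position of a token, so the run ends in $F$. Thus $(v,w)$ is an edge of $\Gamma_m$, and
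\[ p(\partial_0b)=\chi(v)\neq\chi(w)=p(\partial_1b). \]
So $p(\delta b)=1$ for every $p$, and hence $\delta b=1$. Now $A$ is colourable, and the path contradicts Lemma~\ref{lem:marked}(ii).

(ii) Let $B$ and $C$ be the power sets of the vertex set and the edge set of $\Gamma_m$. The edge set is non-empty, since $\Gamma_m$ is not bipartite. Let $\partial_0b$ and $\partial_1b$ be the sets of edges $(v,w)$ with $v\in b$ and with $w\in b$, respectively.

The nodes are $0,\dots,m$, with $o=0$, and $\kappa_q(i)$ is the set of edges on which the run is in state $q$ after $i$ letters. For $1\leq i\leq m$ there is one link from $i-1$ to $i$, with label $\{v\in\two^m:v_i=1\}$. There are two tokens, both with position $m$. Finally, $R=N\times C$, with $\rho(n)=(n,1)$ and $\gamma(n,b)=(n,\delta b)$.

Axioms (A1)--(A4) hold by construction. As $\Gamma_m$ is not bipartite, no $b$ satisfies $\delta b=1$, so the premises in (A5) never hold. The only crowded node is $m$, and the only path from $o$ to it has length $m$.
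\end{proof}

\begin{corollary}\label{cor:core}
The class $\Uh(M_\Aut)$ is finitely axiomatizable if and only if $\Gamma_m$ is bipartite for all but finitely many $m$.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:complete} and compactness, the class is finitely axiomatizable if and only if (A1)--(A5) and finitely many of the axioms $(\pi_m)$ imply the others. Apply Proposition~\ref{prop:redundant}.
\end{proof}

\section{From a many-sorted algebra to a groupoid}\label{s:groupoid}
In this section we simplify the signature without affecting finite axiomatizability. The first step is folklore, and it already suffices for undecidability over arbitrary finite signatures.

\subsection{One sort}
Let $A$ be an algebra with sorts $A_1,\dots,A_s$. We define a one-sorted algebra $A^\circ$ on $A_1\times\dots\times A_s$. For each $i$, it has a binary operation $d_i(x,y)$, which replaces the $i$-th coordinate of $x$ by that of $y$. For each operation $f:A_{i_1}\times\dots\times A_{i_k}\to A_j$, it has an operation $f^\circ(x^1,\dots,x^k)$, which replaces the $j$-th coordinate of $x^1$ by $f(x^1_{i_1},\dots,x^k_{i_k})$. If $f$ is a constant, we take $f^\circ$ to be unary.

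By induction on terms, every operation on $A^\circ$ of positive arity whose coordinates are given by terms of $A$ is a term operation of $A^\circ$.

\begin{lemma}\label{lem:onesort}
For a finite many-sorted algebra $M$, the class $\Uh(M)$ is finitely axiomatizable if and only if $\Uh(M^\circ)$ is.
\end{lemma}
\begin{proof}
Write $x\approx_iy$ for the equation $d_i(x,y)=x$, which in $A^\circ$ says that $x_i=y_i$. Every $A^\circ$ satisfies the following finitely many Horn clauses:
\begin{itemize}
\item the $\approx_i$ are equivalence relations whose intersection is equality;
\item $d_i(x,y)\approx_iy$, and $d_i(x,y)\approx_lx$ for $l\neq i$;
\item for $f$ as above, $f^\circ(\bar x)\approx_lx^1$ for $l\neq j$, and the $\approx_j$-class of $f^\circ(\bar x)$ depends only on the classes of $x^1,\dots,x^k$ under $\approx_{i_1},\dots,\approx_{i_k}$, respectively.
\end{itemize}
Conversely, a model of these clauses is isomorphic to $A^\circ$, where $A_i$ is its quotient by $\approx_i$. This applies in particular to every member of $\Uh(M^\circ)$.

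A homomorphism $A^\circ\to M^\circ$ preserves each $\approx_i$, so it acts coordinatewise. Hence these homomorphisms correspond to the homomorphisms $A\to M$, and $A^\circ\in\Uh(M^\circ)$ if and only if $A\in\Uh(M)$. A sentence about $A^\circ$ translates into one about $A$ by replacing each variable by a tuple. A sentence about $A$ translates into one about $A^\circ$ by replacing each $f$ by $f^\circ$ and equality in sort $i$ by $\approx_i$. The lemma follows.
\end{proof}

\subsection{Adding a switch}
A finite algebra $K$ with at least two elements is \emph{primal} if every operation on $K$ of positive arity is a term operation. In that case the variety generated by $K$ is finitely based, and its members are, up to isomorphism, the algebras $\mathcal C(Z,K)$ of continuous functions from a Boolean space $Z$ to $K$ \cite[\S IV.7, \S V.4]{BS}. So $\Uh(K)$ is finitely axiomatizable and consists of these algebras with $Z\neq\emptyset$.

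Fix a primal algebra $K$ and distinct elements $0,1\in K$. For a one-sorted algebra $A$, let $A^+$ be the algebra with the two sorts $K$ and $A$, their own operations, and the operation $\sw:K\times A\times A\to A$ given by
\[ \sw(k,x,y)=\begin{cases}x&\text{if }k=1,\\ y&\text{otherwise.}\end{cases} \]

\begin{lemma}\label{lem:switch}
For a finite one-sorted algebra $M$, the class $\Uh(M)$ is finitely axiomatizable if and only if $\Uh(M^+)$ is.
\end{lemma}
\begin{proof}
Clearly $A\in\Uh(M)$ if and only if $A^+\in\Uh(M^+)$. A sentence about $A^+$ becomes one about $A$ when the quantifiers over $K$ are written out as finite conjunctions and disjunctions. This proves the `if' part.

For the converse, let $(L,A)$ be an algebra in the signature of $M^+$ with $L\in\Uh(K)$, say $L=\mathcal C(Z,K)$. We identify a clopen set $U\subseteq Z$ with its characteristic function. The clopen sets form a subset of $L$ defined by an equation, and their Boolean operations and the map $k\mapsto k^{-1}(1)$ are given by terms. Write $x\equiv_Uy$ for $\sw(U,x,y)=y$. We claim that $(L,A)\in\Uh(M^+)$ if and only if the following hold:
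\begin{enumerate}
\item each $\equiv_U$ is a congruence on $A$, the relation $\equiv_Z$ is equality, $\equiv_\emptyset$ is total, and $\equiv_{U\cup V}$ is the intersection of $\equiv_U$ and $\equiv_V$;
\item if $U=k^{-1}(1)$, then $\sw(k,x,y)\equiv_Ux$ and $\sw(k,x,y)\equiv_{Z\setminus U}y$;
\item $A/{\equiv_U}\in\Uh(M)$ whenever $U\neq\emptyset$.
\end{enumerate}
If $\Uh(M)$ is finitely axiomatizable, these conditions form a single sentence, so the claim will finish the proof.

In a subalgebra of $(M^+)^X$, each $U$ is also the characteristic function of a subset of $X$, which is non-empty if $U$ is, and $\equiv_U$ is agreement on that subset. So (i)--(iii) hold.

Now assume (i)--(iii). For $z\in Z$, let $\equiv_z$ be the union of the congruences $\equiv_U$ with $z\in U$. The union is directed by (i), so finitely many equations which hold modulo $\equiv_z$ hold modulo a single such $\equiv_U$. By (iii), $A/{\equiv_z}$ therefore satisfies the Horn clauses of $M$ and lies in $\Uh(M)$. By (ii), any homomorphism $A/{\equiv_z}\to M$, together with evaluation at $z$, gives a homomorphism $(L,A)\to M^+$. These homomorphisms separate the elements of $L$. If $x\neq y$ in $A$, then the sets $U$ with $x\equiv_Uy$ form a proper ideal by (i). By compactness some $z$ lies in none of them, so $x\not\equiv_zy$, and $x$ and $y$ are separated as well.
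\end{proof}

\subsection{One operation}
We use Rousseau's theorem \cite{Rousseau}: a finite groupoid with more than one element is primal if it is simple and has no proper subalgebras and no automorphisms other than the identity.

\begin{proposition}\label{prop:groupoid}
From a finite algebra $M$ with binary operations $f_1,\dots,f_r$, where $r\geq 1$, one can compute a finite groupoid $G$ which is finitely q-based if and only if $M$ is.
\end{proposition}
\begin{proof}
Choose a prime $p>r+2$ and let $K=\mathbb Z/p\mathbb Z$. On $G=K\times M$, define
\[
(i,x)*(j,y)=\begin{cases}
(j+1,x)&\text{if }i=j\text{ or }i=0,\\
(2,x)&\text{if }j=i+1,\\
(0,y)&\text{if }(i,j)=(1,0),\\
(0,f_l(x,y))&\text{if }(i,j)=(1,l+2),\ 1\leq l\leq r,\\
(0,x)&\text{otherwise.}
\end{cases}
\]
The cases overlap only at $(i,j)=(0,1)$, where they agree.

For $z=(i,x)$ we have $\sigma(z):=z*z=(i+1,x)$ and $z*\sigma(z)=(2,x)$. Composing with powers of $\sigma$, we obtain for each $k\in K$ a term $c_k$ with $c_k(i,x)=(k,x)$. The term $\varepsilon(z,z'):=\sigma^{p-1}(c_0(z)*z')$ satisfies
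\[ \varepsilon((i,x),(j,y))=(j,x). \]

The first coordinate of $*$ makes $K$ a groupoid in which $i\mapsto i+1$ and all constant maps are term operations. Because of the constants, $K$ has no proper subalgebras and no non-trivial automorphisms. A congruence is invariant under $i\mapsto i+1$, so its classes are the cosets of a subgroup, and $K$ is simple. Hence $K$ is primal. We form $M^+$ using this $K$.

We claim that $G$ and $(M^+)^\circ$ have the same term operations. The second coordinate of $*$ is defined by cases on $(i,j)$. These cases can be expressed with $\sw$, because all functions $K^2\to\{0,1\}$ are term operations of $K$. So $*$ is a term operation of $(M^+)^\circ$.

Conversely, $\varepsilon$ allows us to combine the first coordinate of one $*$-term with the second coordinate of another. It therefore suffices to obtain the operations $f_l$ and $\sw$ as second coordinates of $*$-terms. Let $z=(i,x)$, $z'=(j,y)$ and $z''=(k,u)$. The second coordinate of $c_1(z)*c_{l+2}(z')$ is $f_l(x,y)$. Next, take a unary term $t$ which on $K$ sends $1$ to $1$ and everything else to $0$. Then the second coordinate of $c_1(z)*\varepsilon(z',t(z''))$ is $\sw(k,x,y)$. This proves the claim.

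The proposition now follows from Lemmas~\ref{lem:basic}, \ref{lem:onesort} and~\ref{lem:switch}.
\end{proof}

\section{From an algebra to a skew lattice}\label{s:skew}
Let $M$ be a finite one-sorted algebra whose operations have positive arity. We use Theorem~\ref{th:stalks} to turn axioms for $\Uh(M)$ into axioms for the algebras of $M$-valued partial functions.

Write $[x]^d_c$ for the term $(x\wedge d)\vee c$. For partial functions, the equation $[a]^d_c=[b]^d_c$ says that $a$ and $b$ have the same restriction to $\dom(d)\setminus\dom(c)$. Consider the following finitely many identities, where $f$ ranges over the operations of $M$:
\begin{enumerate}
\item[(S1)] the identities of left-handed strongly distributive skew lattices with zero;
\item[(S2)] $u\wedge v=u$ and $v\wedge u=v$, where $u=f(x_1,\dots,x_k)$ and $v=x_1\wedge\dots\wedge x_k$;
\item[(S3)] $[f(x_1,\dots,x_k)]^d_c=[f([x_1]^d_c,\dots,[x_k]^d_c)]^d_c$.
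\end{enumerate}

Let $\varphi$ be a Horn clause \eqref{eq:horn} in the signature of $M$, with variables $x_1,\dots,x_n$. Take new variables $c$ and $d$, and put $e=d\wedge x_1\wedge\dots\wedge x_n$. The \emph{localization} of $\varphi$ is the quasi-identity obtained by replacing each equation $s_i=t_i$ by $[s_i]^e_c=[t_i]^e_c$, and $\bot$, if it occurs, by $e\vee c=c$.

\begin{proposition}\label{prop:skew}
If $\Phi$ is a set of Horn clauses which axiomatizes $\Uh(M)$, then \textup{(S1)--(S3)} and the localizations of the members of $\Phi$ axiomatize $\Qv(P_M)$.
\end{proposition}
\begin{proof}
The algebra $P_M$ satisfies (S1) and (S2). In $P_M$ we have $[x]^d_c=x$ if $c=0$ and $d\neq0$, and $[x]^d_c=c$ otherwise. This gives (S3). It also shows that the conclusion of the localization of $\varphi\in\Phi$ holds unless $c=0$ and $e\neq0$. In the remaining case all $x_i$ lie in $M$ and the localization reduces to $\varphi$. So the axioms hold in $P_M$, and hence in $\Qv(P_M)$.

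Conversely, let $S$ satisfy the axioms, and apply Theorem~\ref{th:stalks} to its skew lattice reduct. By (S3), if $c$ and $d$ witness $a\sim_hb$, then they also witness that replacing an argument $a$ of $f$ by $b$ does not change the $\sim_h$-class of the value. So $\sim_h$ is a congruence for all the operations. By (S2), we have $h(f(a_1,\dots,a_k))=1$ if and only if $h(a_i)=1$ for all $i$. Thus each stalk $S_h$ is an algebra in the signature of $M$, the quotient by $\sim_h$ is $P_{S_h}$ with all its operations, and
\begin{equation}\label{eq:embed}
S\text{ embeds into }\prod_hP_{S_h}.
\end{equation}

We show that $S_h$ satisfies each $\varphi\in\Phi$. Let $a_1,\dots,a_n\in h^{-1}(1)$, and suppose that $s_i(\bar a)\sim_ht_i(\bar a)$ for $1\leq i\leq k$, with witnesses $c_i$ and $d_i$. Put
\[ c=0\vee c_1\vee\dots\vee c_k,\qquad d=a_1\wedge d_1\wedge\dots\wedge d_k,\qquad e=d\wedge a_1\wedge\dots\wedge a_n, \]
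so that $h(c)=0$ and $h(e)=1$. By \eqref{eq:embed} we may regard the elements of $S$ as partial functions, and $\dom(e)\setminus\dom(c)$ is contained in each $\dom(d_i)\setminus\dom(c_i)$. So the premises of the localization of $\varphi$ hold, and therefore its conclusion does. This conclusion cannot be $e\vee c=c$, as we see by applying $h$. Hence it is $[s_0(\bar a)]^e_c=[t_0(\bar a)]^e_c$, and $s_0(\bar a)\sim_ht_0(\bar a)$.

Thus $S_h\in\Uh(M)$. The homomorphisms $S_h\to M$ extend to homomorphisms $P_{S_h}\to P_M$, which separate all elements, including $0$. By \eqref{eq:embed}, $S\in\Qv(P_M)$.
\end{proof}

\begin{corollary}\label{cor:skew}
The class $\Qv(P_M)$ is finitely axiomatizable if and only if $M$ is finitely q-based.
\end{corollary}
\begin{proof}
If $M$ is finitely q-based, then by Lemma~\ref{lem:basic}(i) and compactness we can take $\Phi$ finite in Proposition~\ref{prop:skew}.

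For the converse, let $A$ be an algebra in the signature of $M$. Since $a\wedge a'=a$ for all $a,a'\in A$, a homomorphism $P_A\to P_M$ is either zero or the extension of a homomorphism $A\to M$. So $A\in\Uh(M)$ if and only if $P_A\in\Qv(P_M)$. A sentence about $P_A$ translates into one about $A$ by distinguishing, for each variable, whether its value is $0$. Hence $\Uh(M)$ is finitely axiomatizable if $\Qv(P_M)$ is.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}
\begin{proof}[Proof of Theorem~\ref{th:main}]
Given $e$, compute the automaton $\Aut$ of Proposition~\ref{prop:graphs} and the finite algebra $M=(M_\Aut)^\circ$. By Proposition~\ref{prop:graphs}, Corollary~\ref{cor:core}, and Lemmas~\ref{lem:onesort} and~\ref{lem:basic}(i), the set $W_e$ is finite if and only if $M$ is finitely q-based.

All operations of $M$ are unary or binary. By Lemma~\ref{lem:basic}(ii), we may make the unary ones binary by adding a dummy variable. Let $G$ be the groupoid computed from $M$ in Proposition~\ref{prop:groupoid}. Then (i) and (ii) are equivalent, and (ii) and (iii) are equivalent by Corollary~\ref{cor:skew}.
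\end{proof}

In particular, neither the finitely q-based finite groupoids nor the other finite groupoids can be enumerated by an algorithm. Moreover, finite bases can be uncomputably long.

\begin{corollary}
There is no computable function $\beta$ such that every finitely q-based groupoid with $n$ elements has a basis of quasi-identities of length at most $\beta(n)$.
\end{corollary}
\begin{proof}
Otherwise, $G$ would be finitely q-based if and only if each of its quasi-identities were derivable from those of length at most $\beta(|G|)$. This is a $\Pi^0_2$ condition, and no $\Pi^0_2$ set is $\Sigma^0_2$-hard.
\end{proof}

\section{Concluding remarks}\label{s:conc}
Jackson \cite{Jackson} proved that the finite basis problem for quasi-identities in a fixed signature is equivalent to the finite basis problem for identities among the finite members of a certain finitely based variety with definable principal congruences. Since Theorem~\ref{th:main} holds in a fixed signature, Tarski's original problem is undecidable already within such a variety. This also gives a new route to McKenzie's theorem.

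We have not determined the exact complexity of being finitely q-based. The definition is a $\Sigma^0_3$ condition, and our lower bound is $\Sigma^0_2$.

Finally, the skew lattices in Theorem~\ref{th:main} carry one additional binary operation, and some additional structure is necessary in the left-handed strongly distributive case: for a finite set $M$ without operations, Corollary~\ref{cor:skew} gives a finite axiomatization. We do not know whether the problem is undecidable for arbitrary finite skew lattices in the signature $\wedge,\vee$ alone, or even for finite lattices.

\end{document}
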